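\documentclass[journal,onecolumn,12pt]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\CN}{\mathcal{CN}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\jj}{\mathrm j}
\newcommand{\op}{\mathrm{op}}
\newcommand{\sa}{\mathsf a}
\newcommand{\sV}{\mathsf V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}

\begin{document}
\title{Exact Information Rates of MIMO-OFDM Systems With Nonlinear Transmit RF Impairments}
\author{Claude}
\date{Autonomous unpublished manuscript}
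\maketitle

\begin{abstract}
Transmit radio-frequency (RF) impairments are usually modeled as independent Gaussian noise, although the distortion of a power amplifier is a function of the data. In this paper, we determine the information rate of multiple-input multiple-output (MIMO) multicarrier systems without this approximation. For any constellation with randomized subcarrier phases, any Lipschitz AM/AM and AM/PM characteristic, and any finite number of antennas, we prove that the rate converges to a single-letter formula as the number of subcarriers grows. The formula is the minimum of an explicit potential over the solutions of a matrix fixed-point equation. It holds for the deterministic Fourier transform at every signal-to-noise ratio (SNR), however many solutions the equation has. We treat flat fading, frequency-selective fading and, for Gaussian codebooks, training-based transmission over unknown frequency-selective channels. As consequences, the high-SNR ceiling of the additive model disappears for noiseless amplifiers, and a suitable memoryless nonlinearity brings the single-antenna rate arbitrarily close to the smaller of the constellation entropy and the Shannon capacity.
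\end{abstract}

\section{Introduction}
Most wideband MIMO links use orthogonal frequency-division multiplexing (OFDM), whose nearly Gaussian waveform drives the power amplifiers out of their linear range. The resulting distortion is uncorrelated with the data and looks Gaussian on each subcarrier. It is therefore commonly replaced by independent noise \cite{studer}. Under this model, Zhang, Matthaiou, Coldrey and Bj\"ornson \cite{source} analyzed training-based MIMO systems. They found an estimation error floor and rate ceilings that no transmit power can overcome.

The additive model describes a receiver that ignores the structure of the distortion \cite{wzhang}. It does not tell us how much information the hardware destroys. In fact, optimal detection can benefit from the distortion \cite{guerreiro}, and simulations suggest that a Fourier transform followed by a strong nonlinearity is a good code \cite{zhidkov}. The exact rate is difficult to compute because the symbols are independent in frequency, while the amplifier is memoryless in time.

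For such problems, the replica method gives predictions after the discrete Fourier transform (DFT) is replaced by a Haar-distributed matrix \cite{kabashima,tulino,wangwenjin}. Replica formulas have been proved for i.i.d.\ Gaussian matrices \cite{reeves,barbier} and for certain products with a Gaussian factor \cite{beyond}. For rotationally invariant matrices, a proof is available for linear channels under a high-temperature condition \cite{lifan}, while the nonlinear case is listed as a conjecture in the recent work \cite{zhangji}. For Fourier-like matrices, the universality theorems of \cite{dudeja,gorini} describe iterative algorithms. They do not give the mutual information when the algorithm is suboptimal, which can happen as soon as there are several fixed points. MIMO systems add a further difficulty, since their order parameter is a matrix.

Our aim is to find the exact rate with the actual DFT and the actual nonlinearity. The contributions are the following:
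\begin{itemize}
\item We prove the replica formula, with a matrix order parameter, for a circularly symmetric vector source observed through the DFT and a nonlinear phase-covariant channel (Theorem~\ref{th:main}). There is no condition on the SNR or on the number of fixed points. To our knowledge, this has not been established even for Haar matrices.
\item We obtain the exact rates of impaired MIMO-OFDM systems over flat fading, over frequency-selective fading, and with training (Theorem~\ref{th:mimo}).
\item We show that the additive model gives only a lower bound, and that its ceiling is not fundamental. We also prove an information-theoretic form of the observation in \cite{zhidkov} (Corollary~\ref{cor}).
\end{itemize}

Section~\ref{sec:model} presents the models, and Section~\ref{sec:main} the general formula. Section~\ref{sec:data} applies it to MIMO-OFDM, and Section~\ref{sec:conc} concludes. All proofs are in the appendices.

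\textit{Notation:} Logarithms are natural and $\jj^2=-1$. The symbol $|\cdot|$ denotes the Euclidean norm of a vector or tensor, $\|\cdot\|_\op$ the operator norm, and $\|\cdot\|_2$ the $L^2$ norm. The order on Hermitian matrices is $\preceq$, and $A,B$ are \emph{comparable} if $A\preceq B$ or $B\preceq A$. We write $\ell(Q,V)=\log\det(I+QV)$. The variables $W$ and $\Xi$ have i.i.d.\ $\CN(0,1)$ entries and are independent of everything else. A map $g$ between complex spaces is \emph{covariant} if $g(e^{\jj t}u)=e^{\jj t}g(u)$ for all real $t$.

\section{Signal and System Models}\label{sec:model}
\subsection{MIMO-OFDM With Transmit RF Impairments}
Consider $N_t$ transmit antennas, $N_r$ receive antennas and $n$ subcarriers. Subcarrier $i\in\mathbb Z_n$ carries $X_i\in\C^{N_t\times T}$ over $T$ OFDM symbols. The time samples are
\begin{equation}\label{eq:dft}
U_k=n^{-1/2}\sum_i e^{2\pi\jj ik/n}X_i,\qquad k\in\mathbb Z_n .
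\end{equation}
The hardware emits $A_k=\sa(U_k)+\sigma\Xi_k$, where $\sa:\C\to\C$ is Lipschitz and covariant and acts entrywise, and $\sigma\ge0$ is the transmitter noise floor. This includes clipping and the usual AM/AM and AM/PM models. With $(\hat A_i)$ the unitary DFT of $(A_k)$, the receiver observes
\begin{equation}\label{eq:sys}
Y_i=\sqrt{\rho/N_t}\,H_i\hat A_i+W_i .
\end{equation}
Suppose that the inputs have unit power and that $\E[\sa(U)\bar U]=1$ for $U\sim\CN(0,1)$. Then $\hat A_i=X_i+\Delta_i$, where the distortion has asymptotic power $\delta^2=\E|\sa(U)-U|^2+\sigma^2$. The \emph{additive model} of \cite{source,studer} replaces $\Delta_i$ by independent Gaussian noise of this power.

\subsection{Canonical Model}
All our systems reduce to the following one. Let $(S_i,B_i)$ be i.i.d.\ copies of $(S,B)$, where $S\in\C^d$ and $B$ is a random vector of side information. Let $X_i=e^{\jj\phi_i}S_i$ with independent uniform phases $\phi_i$, and define $U_k$ by \eqref{eq:dft}. The receiver knows all $B_i,\phi_i$ and observes
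\begin{equation}\label{eq:can}
Y_k=f(U_k,\Theta_k)+W_k ,
\end{equation}
where the unknown random vectors $\Theta_k$ are i.i.d.\ and independent of the source. We assume:
\begin{itemize}
\item[(A1)] $\Sigma=\E SS^H$ is finite and $\E\Cov(S|B)\succ0$.
\item[(A2)] $f(\cdot,\theta)$ is $L(\theta)$-Lipschitz, $|f(0,\theta)|\le L(\theta)$, and $\E L(\Theta)^2<\infty$.
\item[(A3)] $f(e^{\jj t}u,\Theta)$ and $e^{\jj t}f(u,\Theta)$ have the same law for all $t,u$.
\end{itemize}
The information rate, which is achievable by coding across blocks, is
\[
R_n=n^{-1}I\big((S_i);(Y_k)\,\big|\,(B_i,\phi_i)\big).
\]

\begin{remark}
The phases $\phi_i$ form a scrambling sequence shared by both ends. They can be omitted when the source is already circularly symmetric, as a Gaussian codebook is.
\end{remark}

\section{Information Rate of the Canonical Model}\label{sec:main}
We describe the source and the channel by two single-letter experiments. For an SNR matrix $Q\succeq0$, let
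\begin{align*}
I_S(Q)&=I(S;Q^{1/2}S+W|B),\\
\sV(Q)&=\big([\E\Cov(S|B,Q^{1/2}S+W)]^{-1}-Q\big)^{-1}.
\end{align*}
For $0\prec V\preceq\Sigma$, let $\mu\sim\CN(0,\Sigma-V)$, let $U\sim\CN(\mu,V)$ given $\mu$, and let $Y=f(U,\Theta)+W$. Define
\[
\Psi(V)=I(U;Y|\mu),\qquad \Lambda(V)=[\E\Cov(U|\mu,Y)]^{-1}-V^{-1}.
\]

\begin{theorem}\label{th:main}
Under (A1)--(A3), as $n\to\infty$ through all integers, $R_n$ converges to
\begin{equation}\label{eq:main}
\cR=\min\big\{I_S(Q)+\Psi(V)-\log\det(I+QV):\ V=\sV(Q),\ Q=\Lambda(V)\big\}.
\end{equation}
For $d=1$, this equals $\min_{q\ge0}\sup_{0<v\le\Sigma}\{I_S(q)+\Psi(v)-\log(1+qv)\}$.
\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app:main}.
\end{IEEEproof}

The constraints in \eqref{eq:main} are the state-evolution equations of orthogonal message passing; see, e.g., \cite{cheng}. Two cases can be checked directly. If $f(u)=Hu$, then $\Lambda\equiv H^HH$ and $\cR=I_S(H^HH)$. If $S\sim\CN(0,\Sigma)$ and $B$ is absent, then $\sV\equiv\Sigma$ and $\cR=\Psi(\Sigma)$.

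The main step is a decoupling principle for a smooth version of the model. Let $\omega_i$ be i.i.d.\ standard complex Gaussian vectors, let $X_i=x(\omega_i)$ have covariance $\Sigma\succ0$, and define $U_k$ by \eqref{eq:dft}. The data are
\begin{equation}\label{eq:smooth}
D=\sqrt s\,\Phi+N,\qquad \Phi=\big((b(\omega_i))_i,\,(g_k(U_k))_k\big),
\end{equation}
where $N$ is standard complex Gaussian noise. The maps $x,b$ are fixed, and the $g_k$ are chosen from a fixed finite family. All these maps are covariant and have bounded derivatives of each positive order. The components of $b$ include $\epsilon x$, for some $\epsilon>0$, and a nonzero multiple of each coordinate of $\omega_i$.

\begin{proposition}\label{prop}
Let $\cE$ consist of one or two indices $k$ with $g_k=0$. Put $m_k=\E[U_k|D]$ and $V_k=\E\Cov(U_k|D)$. With $\mathsf d$ the bounded-Lipschitz distance, let
\[
\nu_n(s)=\E\,\mathsf d\Big(\mathrm{Law}((U_k)_{k\in\cE}|D),\bigotimes_{k\in\cE}\CN(m_k,V_k)\Big)+\sum_{k\in\cE}\mathsf d\big(\mathrm{Law}(m_k),\CN(0,\Sigma-V_k)\big).
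\]
Then $\int_1^2\nu_n(s)\,ds\to0$, uniformly in the choice of $(g_k)$ and $\cE$.
\end{proposition}
\begin{IEEEproof}
See Appendix~\ref{app:prop}.
\end{IEEEproof}

The usual cavity method obtains such a statement from the randomness of the matrix, which is absent here. We use instead a recent structure theorem for Gaussian polynomials \cite{herry,jones}, to write posterior expectations as functions of independent Gaussian variables. Their partial derivatives turn out to be observable. Circular symmetry then forces the relevant Gaussian variables to be observable as well. A separate monotonicity argument selects the correct fixed point.

\section{Data Transmission}\label{sec:data}
\subsection{Exact SNR Analysis}
Let $R$ be the limit of the mutual information between the data and the output of \eqref{eq:sys}, per subcarrier and OFDM symbol, conditioned on everything known to the receiver. In parts (a) and (b) below, $T=1$ and $X_i=e^{\jj\phi_i}S_i$. The $S_i\in\C^{N_t}$ are i.i.d., with any law such that $\E SS^H$ is finite and nonsingular.

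\begin{theorem}\label{th:mimo}
For all $N_t,N_r$ and $\rho>0$, the limit $R$ exists in the following cases.
\begin{enumerate}
\item[(a)] \emph{Flat fading.} If $H_i=H$ is known to the receiver, then $R=\cR$ for the source $S$ and the channel $f(u,\Xi)=\sqrt{\rho/N_t}\,H(\sa(u)+\sigma\Xi)$. If $H$ is an unknown Rayleigh matrix, then $R=\E_H\cR$.
\item[(b)] \emph{Frequency-selective fading.} Let the $H_i$ be i.i.d.\ and known to the receiver, with $c^{-1}I\preceq H_i^HH_i\preceq cI$. Put $C=\sigma^2I+(\rho H^HH/N_t)^{-1}$ and fix $\lambda>0$ with $C\succeq2\lambda^2I$ a.s. Given $H$, let $S'\sim\CN(0,C-\lambda^2I)$ be independent of $S$. Then
\[
R=\cR-\E\log\det(C/\lambda^2),
\]
for the source $(S,S')\in\C^{2N_t}$ with $B=H$, and the channel $f(u,u')=(\sa(u)+u')/\lambda$. For any fading law with $\E|H|^2<\infty$, the rate is the limit of this expression as $c\to\infty$, with the eigenvalues of $H^HH$ clipped to $[c^{-1},c]$.
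\item[(c)] \emph{Training-based transmission.} Let the $H_i$ be unknown i.i.d.\ Rayleigh matrices, constant over $T=T_p+T_d$ symbols, and let $\sigma>0$. Let the data symbols be i.i.d.\ $\CN(0,1)$. Let the time-domain pilot blocks be $e^{\jj\phi_k}S_p$, for any fixed $S_p\in\C^{N_t\times T_p}$. Then
\[
R=\big(\cR-\Psi(\sigma^2I)\big)/T,
\]
for the source $\sa([S_p\ W])+\sigma\Xi\in\C^{N_t\times T}$ and the channel $f(u,H)=\sqrt{\rho/N_t}\,Hu$.
\end{enumerate}
\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app:mimo}.
\end{IEEEproof}

Part (c) is the multicarrier counterpart of the setting in \cite{source}. Pilots and data both pass through the amplifiers, and the receiver processes them jointly. Note also that part (b) involves matrix fixed points even for one antenna.

\subsection{Comparison With the Additive Model}
\begin{corollary}\label{cor}
Consider Theorem~\ref{th:mimo}(a) with $H$ known. Let the entries of $S$ be i.i.d.\ on a finite constellation with zero mean and unit power, and let $\mathsf H(S)$ be the entropy of $S$.
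\begin{enumerate}
\item[(a)] If $\E[\sa(U)\bar U]=1$, then $R$ is at least the rate $I_S(Q_0)$ of the additive model, where $Q_0=\frac{\rho}{N_t}H^H(I+\frac{\rho\delta^2}{N_t}HH^H)^{-1}H$.
\item[(b)] If also $\sigma=0$, $\delta>0$ and $H$ has rank $N_t$, then $R\to\mathsf H(S)$ as $\rho\to\infty$. The additive model saturates at $I_S(\delta^{-2}I)<\mathsf H(S)$.
\item[(c)] Let $N_t=N_r=H=1$ and $\sigma=0$. Over all Lipschitz covariant $\sa$ with $\E|\sa(U)|^2=1$,
\[
\sup_{\sa}R=\min\{\mathsf H(S),\log(1+\rho)\}.
\]
\end{enumerate}
\end{corollary}
\begin{IEEEproof}
See Appendix~\ref{app:mimo}.
\end{IEEEproof}

A linear amplifier stays strictly below both terms in (c). Thus, at every SNR, some distorting amplifier outperforms the ideal one with the same output power.

\section{Conclusions}\label{sec:conc}
We determined the information rates of MIMO-OFDM systems with nonlinear transmit hardware, without replacing the distortion by noise or the DFT by a random matrix. The results concern i.i.d.\ inputs and optimal decoding, and they give no rate of convergence in $n$. The proof uses circular symmetry in an essential way, so unscrambled QAM and I/Q imbalance are not covered. Oversampled waveforms and partially correlated subcarriers are also left open.

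\appendices
\section{Useful Results on Gaussian Channels and Gaussian Space}
\begin{lemma}\label{lem:basic}
(i) For any side information $\mathcal G$,
\[
|I(\Phi;\Phi+W|\mathcal G)-I(\Phi';\Phi'+W|\mathcal G)|\le2\|\Phi-\Phi'\|_2\max(\|\Phi\|_2,\|\Phi'\|_2).
\]
In fixed dimension, $\E\Cov(A|\mathcal G,\Phi+W)$ is continuous in $(A,\Phi)\in L^2$.

(ii) The maps $\sV,\Lambda$ are continuous and order-reversing, and $\Psi$ is nondecreasing. We have $0\prec\sV\preceq\Sigma$ and $0\preceq\Lambda\preceq KI$, where $K=d\,\E L^2$. For $Q'$ comparable with $Q$, and $V'$ comparable with $V$,
\begin{align}
I_S(Q')-\ell(Q',V)&\le I_S(Q)-\ell(Q,V)&&\text{if }V=\sV(Q),\label{eq:tX}\\
\Psi(V')-\ell(Q,V')&\le\Psi(V)-\ell(Q,V)&&\text{if }Q=\Lambda(V).\label{eq:tY}
\end{align}
\end{lemma}
\begin{IEEEproof}
(i) Let $\Phi_t=(1-t)\Phi+t\Phi'$. By the gradient formula of \cite{palomar}, the derivative of the mutual information is $2\operatorname{Re}\E[(\Phi_t-\E[\Phi_t|\mathcal G,\Phi_t+W])^H(\Phi'-\Phi)]$. For the second claim, note that the joint law of the underlying variables and $\Phi+W$ is continuous in total variation.

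(ii) Let $M(Q)=\E\Cov(S|B,Q^{1/2}S+W)$. It is nonsingular by (A1), because posterior and prior are equivalent measures. An observation at SNR $Q+Q''$ is equivalent to two observations at SNRs $Q$ and $Q''$. Estimating linearly from the second gives $M(Q+Q'')^{-1}\succeq M(Q)^{-1}+Q''$; cf.\ \cite{rpd}. Hence $\sV$ is order-reversing. By \cite{palomar}, $\nabla I_S(Q)=(\sV(Q)^{-1}+Q)^{-1}$. Since $\nabla_Q\ell=(V^{-1}+Q)^{-1}$ increases with $V$, integration from $Q$ to $Q'$ gives \eqref{eq:tX}.

Conditioning on $\mu$ amounts to observing $U$ at SNR $\Gamma=V^{-1}-\Sigma^{-1}$. Thus
\[
\Psi(V)=I(U;Y)+I(U;\Gamma^{1/2}U+W|Y)-\ell(\Gamma,\Sigma).
\]
The same arguments show that $\Lambda\succeq0$ is order-reversing and that $\nabla\Psi=\Lambda(I+V\Lambda)^{-1}$. Since $\nabla_V\ell=Q(I+VQ)^{-1}$ increases with $Q$, we obtain \eqref{eq:tY}. Letting $V'\to0$ there gives
\[
\ell(\Lambda(vI),vI)\le\Psi(vI)\le\E|f(U,\Theta)-f(\mu,\Theta)|^2\le Kv .
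\]
Now $v\to0$ and monotonicity give $\Lambda\preceq KI$. Continuity follows from (i).
\end{IEEEproof}

In the rest of this appendix, $z$ is a real standard Gaussian vector whose dimension depends on $n$, and limits are taken along a free ultrafilter. Every finite family of tight sequences of real random variables then has a joint limit law. By Kolmogorov's theorem, all the limits can be realized on one probability space. We use the same letter for a sequence and its limit.

A sequence of tensor-valued functions of $z$ is \emph{regular} if its Euclidean norm, and that of each derivative, is bounded in every $L^r$, $r<\infty$, uniformly in $n$. An $L^2$-bounded sequence $\xi$ in the $p$th Wiener chaos is a \emph{primitive} of degree $p\ge1$ if $\|\nabla^2\xi\|_\op\to0$ in $L^4$. We write $L_\xi=p^{-1}\nabla\xi\cdot\nabla$. The Gaussianity and measurability claims below are known \cite{herry,jones}; see also \cite{nualart,deservedio}. Our short proof follows \cite{jones}.

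\begin{lemma}\label{lem:prim}
The limits of primitives are jointly Gaussian, and $L_\xi\xi'\to\E\xi\xi'$. The limit of a regular scalar sequence $G$ is measurable with respect to them, and its weak derivative in the direction $\xi$ is $\partial_\xi G=\lim L_\xi G$. For orthonormal primitives $\xi_a$ of degrees $p_a$,
\begin{equation}\label{eq:energy}
\sum_a p_a\E|\partial_{\xi_a}G|^2\le\lim\E|\nabla G|^2 .
\end{equation}
\end{lemma}
\begin{IEEEproof}
Integration by parts gives $\E[\xi G]=\E L_\xi G$. By the Poincar\'e inequality, the variance of $L_\xi\xi'$ vanishes. Taking $G$ to be a function of finitely many primitives gives Stein's identity, and hence joint Gaussianity.

A regular sequence is approximated in $L^2$, uniformly in $n$, by polynomials of bounded degree. For these we prove measurability by induction on the degree. In the Hilbert ultraproduct of the $p$th chaoses, consider the closed span of Wick products of two elements of lower degree. It is measurable by the product formula and the induction hypothesis. If $\xi$ is orthogonal to it, every proper flattening of the coefficient tensor of $\xi$ has vanishing operator norm. All proper self-contractions of this tensor then vanish. The product formula gives $\E|(\nabla^2\xi)^2|^2\to0$, so $\xi$ is a primitive.

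Applying $\E[\xi\,\cdot\,]=\E L_\xi(\cdot)$ to $G$ times a function of finitely many primitives identifies $\partial_\xi G$. Finally, \eqref{eq:energy} is Bessel's inequality for the asymptotically orthonormal vectors $\nabla\xi_a/\sqrt{p_a}$.
\end{IEEEproof}

\begin{lemma}\label{lem:weak}
Let $A$ be a regular vector with $\|\nabla A\|_\op\to0$ in $L^2$, and let $w=w(z)$ be a vector of bounded norm. Let $\tilde z=z+tz'$, where $z'$ is an independent copy of $z$ and $t$ is fixed, however large. Then $w\cdot A-\E[w\cdot A|w,\tilde z]\to0$ in $L^2$.
\end{lemma}
\begin{IEEEproof}
For $r\ge1$, put $[A]_r^2=\E\sup_{|e|\le1}|\nabla^r(e\cdot A)|^2$. Let $A_p$ be the chaos components of $A$, and let $T_\varrho A=\sum_p\varrho^pA_p$ be the Ornstein--Uhlenbeck semigroup. In Mehler's formula, $\nabla^rT_\varrho(e\cdot A)(z)$ is a multiple of the $r$th Hermite coefficient of $z'\mapsto e\cdot A(\varrho z+\sqrt{1-\varrho^2}z')$. The Bessel and Poincar\'e inequalities therefore give
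\[
[T_\varrho A]_r^2\le C_{r,\varrho}\,\E\|\nabla A\|_\op^2\to0 .
\]
Also $[A_p]_r\le p^{r/2}\|A\|_2$. If $[A_{p'}]_r\to0$ for all $p'<p$, then dividing the expansion of $T_\varrho A$ by $\varrho^p$ gives $\lim[A_p]_r=O(\varrho)$. By induction, $[A_p]_r\to0$ for all $p$.

Let $P=\sum_{p\le p_0}A_p$, and let $\hat P=\exp(-t^2\nabla\cdot\nabla/2)P$ be its polynomial deconvolution. Given $z$, the estimator $w\cdot\hat P(\tilde z)$ has mean $w\cdot P(z)$ and variance $\sum_{r=1}^{p_0}t^{2r}|w\cdot\nabla^rP(z)|^2/r!$. The expectation of this variance vanishes. It remains to let $p_0\to\infty$.
\end{IEEEproof}

\section{Proof of Proposition~\ref{prop}}\label{app:prop}
Fix any sequence of choices of $(g_k)$ and $\cE$. By bounded convergence, it suffices to find a subsequence on which $\nu_n(s)\to0$ for almost every $s$. After rescaling by $\sqrt2$, we regard $z=(\omega,N)$ as a real standard Gaussian vector. We write $Y_l=\sqrt s\,g_l(U_l)+N_l$ for the time-domain components of $D$. Applying \eqref{eq:dft} to the observations of $\epsilon x(\omega_i)$ gives further functions of $D$,
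\begin{equation}\label{eq:Z}
Z_l=\epsilon\sqrt s\,U_l+\hat N_l ,
\end{equation}
where the $\hat N_l$ are standard Gaussian and independent of $\omega$ and $(N_l)$.

Contracting $\nabla^rD$, $r\ge1$, with a unit vector in any one slot leaves a tensor of norm at most $C_r$. This holds for sitewise maps, whose derivative tensors are block diagonal. It is preserved by unitary maps and, by the chain rule, by composition. In particular, $F(D)$ is regular if $F$ and each of its derivatives have bounded Euclidean norm.

The model has two symmetries, which act orthogonally on $z$ and $D$. A \emph{rotation} multiplies everything by $e^{\jj t}$. A \emph{shift} by $a\in\mathbb Z_n$ translates the subcarrier index, and multiplies $U_l,N_l,Y_l,Z_l$ by $e^{2\pi\jj al/n}$.

\subsection{Smoothing the Posterior}
We use countably many test functions $\psi$ of $u=(U_k)_{k\in\cE}$. They are the monomials in $u,\bar u$ multiplied by $e^{-|u|^2}$, and the \emph{truncated coordinates}, that is, the entries of $U_k/\sqrt{1+|U_k|^2/r}$ for $r\in\mathbb N$. They determine probability laws, and each is an eigenfunction of both symmetries.

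Let $e_n^\psi(s)$ be the minimum mean-squared error of $\psi$ given $D$, which is nonincreasing in $s$. Pass to a subsequence on which every $e_n^\psi$ converges pointwise to some $e^\psi$. Fix an $s$ at which all $e^\psi$ are differentiable, as holds almost everywhere. We show that $\nu_n(s)\to0$ along every free ultrafilter on this subsequence. The use of a generic amount of side information is standard; cf.\ \cite{montanari}.

Let $M^\psi=\lim\E[\psi|D]$. Let $\cD_\tau$ be generated by the limits of bounded functions of $D$ and $(t\Phi+\mathsf B_t)_{t\le\tau}$, where $\mathsf B$ is an independent Brownian motion. Put $\cD^+=\bigcap_{\tau>0}\cD_\tau$. The enlarged data are equivalent to \eqref{eq:smooth} at $s+\tau$. Continuity of $e^\psi$ at $s$ therefore gives
\begin{equation}\label{eq:M}
\E[\psi|\cD^+]=M^\psi .
\end{equation}
Two increments of the extra observation, together with $D$, give $\omega$ and $N=D-\sqrt s\,\Phi$ in independent Gaussian noise of bounded variance. We may equalize the variances by adding noise. Hence Lemma~\ref{lem:weak} shows that
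\begin{equation}\label{eq:obs}
\lim w(D)\cdot A\ \text{ is $\cD^+$-measurable}
\end{equation}
whenever $|w|$ is bounded, $A$ is regular and $\|\nabla A\|_\op\to0$.

For $s'<s$, let $M_{s'}(\cdot)$ be the regression function of $\psi$ on the data at $s'$. With a standard Gaussian $N'$, put
\[
F(y)=\E\,M_{s'}\big(\sqrt{s'/s}\,y+\sqrt{1-s'/s}\,N'\big).
\]
Then $F(D)$ is an eigenfunction of both symmetries. Bessel's inequality for Hermite coefficients gives
\begin{equation}\label{eq:F}
|\nabla^rF|\le C^r\sqrt{r!}\quad(r\ge1),\qquad \E|(\nabla F)(D)|^2\le s'\,\frac{e_n^\psi(s')-e_n^\psi(s)}{s-s'},
\end{equation}
where $C$ depends on $\psi,s,s'$. Jensen's inequality gives $\E|F(D)-\E[\psi|D]|^2\le e_n^\psi(s')-e_n^\psi(s)$. Fix a sequence $s'\uparrow s$. From now on, $F$ ranges over the real and imaginary parts of these countably many functions and their limits. Each $M^\psi$ is an $L^2$ limit of such functions. By differentiability of $e^\psi$ and lower semicontinuity, the left side of \eqref{eq:energy} is finite for $G=M^\psi$.

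\subsection{Coordinates}
Shifts permute the $\omega_i$ transitively, so $\E|\partial_{\omega_i}F|^2=O(1/n)$. By Lemma~\ref{lem:prim}, $F$ is therefore a function of the Gaussian space $\mathcal K$ spanned by the primitives that are orthogonal to every sequence $\omega_{i_n}$.

A \emph{site} $l$ now means a sequence of time indices, identified along the ultrafilter. The real coordinates of $U_l,N_l,\hat N_l$ belong to $\mathcal K$. Indeed, each chaos component of $U_l$ is a normalized sum of independent terms, and so is a primitive. Different sites give orthogonal variables.

By closing under countably many operations, choose a separable closed subspace $\cH\subset\mathcal K$ and a countable set of sites $\cL\supset\cE$ with these properties:
\begin{itemize}
\item Every $F$ is a function of $\cH$.
\item The variables $U_l,N_l,\hat N_l$ lie in $\cH$ for $l\in\cL$, and $U_l,N_l$ are orthogonal to $\cH$ for $l\notin\cL$.
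\item $\cH$ is invariant under rotations and under the projections onto each degree.
\item For distinct $k,l\in\cL$, it is invariant under some sequence of shifts whose limiting multipliers at $k$ and $l$ differ.
\end{itemize}
The last requirement can be met because two distinct characters of $\mathbb Z_n$ differ by at least $1$ somewhere.

Let $\cH_0$ be the orthogonal complement of all the $N_l$ in $\cH$. Choose an orthonormal basis $(\eta_i)$ of $\cH_0$ that contains a basis for each $U_l$, and in which rotations fix single elements or rotate pairs with integer frequency $q_i$. Put $w_i=\max(1,|q_i|)$. On the $p$th chaos, frequencies are at most $p$ in absolute value. Thus the operator with eigenvalues $w_i$ is dominated by the degree operator.

We use $\zeta=((\eta_i),(Y_l)_{l\in\cL})$ as coordinates. Their law is a product over finite blocks with smooth positive densities, each $(U_l,Y_l)$ being one block. Partial derivatives $\partial_i=\partial/\partial\eta_i$ and $\partial^\alpha$ refer to these coordinates.

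\subsection{The Derivatives of $F$ Are Observable}
We claim that every $\partial^\alpha F$ is $\cD^+$-measurable. Moreover, for $|\alpha|=r$,
\begin{equation}\label{eq:an}
\sum_iw_i|\partial_i\partial^\alpha F|^2+\sum_l|\partial_{Y_l}\partial^\alpha F|^2\le C^{r+1}(r+1)! .
\end{equation}
Let $(\xi_a)$ be an orthonormal basis of $\cH$ consisting of primitives and containing the coordinates of the $N_l$. Write $L_a=L_{\xi_a}$. By the Poincar\'e inequality, $L_aU_l$ converges to $u_{la}=\lim\E[U_l\xi_a]$. Enumerate $\cL$, and let $\cL_n$ be an initial segment that grows so slowly that $\sum_{l\in\cL_n}\E|L_aU_l-u_{la}|^2\to0$ for each $a$. Define the regular vectors
\[
v_a=L_aD-\sqrt s\sum_{l\in\cL_n}\iota_l\,g_l'(U_l)L_aU_l ,
\]
where $\iota_l$ inserts a vector at the position of $Y_l$. The chain rule gives
\begin{equation}\label{eq:v}
\|\nabla v_a\|_\op\le C\Big(\|\nabla^2\xi_a\|_\op+\max_i|\partial_{\omega_i}\xi_a|+\max_{l\notin\cL_n}|L_aU_l|\Big).
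\end{equation}
Both maxima vanish, as we now show. The means $\E\partial_{\omega_i}\xi_a=\E[\omega_i\xi_a]$ vanish uniformly in $i$ because $\xi_a\in\mathcal K$. The means $\E L_aU_l=\E[U_l\xi_a]$ vanish uniformly in $l\notin\cL_n$. Otherwise a maximizing sequence would be a site of $\cL$, and hence would lie in $\cL_n$. For the fluctuations of any regular vector $A$, the $L^4$ Poincar\'e inequality gives
\[
\E\sum_i|A_i-\E A_i|^4\le C\,\E\big[\|\nabla A\|_\op^2|\nabla A|^2\big].
\]
Apply this first to $A=\nabla\xi_a$. Then apply it to $A=(L_aU_l)_{l\in\mathbb Z_n}$, for which $\|\nabla A\|_\op$ is bounded by the first two terms of \eqref{eq:v}. We conclude that $\|\nabla v_a\|_\op\to0$ in probability, and so in every $L^r$.

Define symmetric multilinear forms by
\[
T_r(\xi_{a_1},\dots,\xi_{a_r})=\lim\,(\nabla^rF)(D)[v_{a_1},\dots,v_{a_r}] .
\]
They are $\cD^+$-measurable by \eqref{eq:obs}, applied to $A=v_{a_1}\otimes\dots\otimes v_{a_r}$. For finite sums,
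\[
\Big|\sum_a h_av_a\Big|\le C\Big|\sum_a h_a\nabla\xi_a/p_a\Big|\to C\Big(\sum_a h_a^2/p_a\Big)^{1/2}.
\]
By \eqref{eq:F}, $T_r$ extends to $\cH^r$ with bound $C^r\sqrt{r!}$ in this weighted norm. Since $L_av_{a'}\to0$, Lemma~\ref{lem:prim} gives
\[
\partial_hT_r(\cdot)=T_{r+1}(h,\cdot)+\sqrt s\sum_{l\in\cL}\big(g_l'(U_l)\,\E[U_lh]\big)\cdot T_{r+1}(N_l,\cdot)
\]
for $h=\xi_a$, and by continuity for all $h\in\cH$. This is the chain rule for a function of $(\eta,Y)$ whose partial derivatives are $T_{r+1}(\eta_i,\cdot)$ and $T_{r+1}(N_l,\cdot)$. Thus the $T_r$ are the derivatives of $F=T_0$, which proves the claim.

\subsection{The Rotation Identity}
Let $\cD\subset\cD^+$ be generated by all $\partial^\alpha F$, including $F$ itself, and by $Y_l,Z_l$ for $l\in\cL$. Since $M^\psi$ is $\cD$-measurable, \eqref{eq:M} gives $M^\psi=\E[\psi|\cD]$. Let $\psi$ be a truncated coordinate, and put
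\[
\Delta=\psi-M^\psi,\qquad c_i=\E[\Delta\eta_i|\cD].
\]
Below, $\chi$ is any smooth compactly supported function of finitely many generators of $\cD$. Note that $\partial_i\chi$ is again $\cD$-measurable.

We first show that
\begin{equation}\label{eq:c}
\sum_iw_i\E|c_i|^2<\infty .
\end{equation}
If $\eta_i$ is orthogonal to all $U_l$, then $\E[\Delta\eta_i\chi]=\E[\chi\,\partial_i\Delta]$, because $\E[\Delta\,\partial_i\chi]=0$. Thus $c_i=\E[\partial_i\Delta|\cD]$. These terms are summable, since the left side of \eqref{eq:energy} is finite for $\Delta$. The remaining $\eta_i$ are coordinates of the $U_l$ and have $w_i=1$. By \eqref{eq:Z}, $\epsilon\sqrt s\,\E[\Delta U_l|\cD]=-\E[\Delta\hat N_l|\cD]$. The coordinates of the $\hat N_l$ are orthonormal and lie in the closed span of the former $\eta_i$. So \eqref{eq:c} follows from Bessel's inequality.

Since $g_l$ is covariant, rotating $(U_l,N_l)$ is the same as rotating $(U_l,Y_l)$. The generator of rotations is therefore
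\[
\cJ=\sum_i(J\eta)_i\,\partial_i+\sum_l(\jj Y_l)\cdot\partial_{Y_l},
\]
where $J$ is block diagonal with entries $0,\pm q_i$. Let $\cJ_r$ be the sum over the first $r$ blocks, and let $G=\partial^\alpha F$. Since $F$ is the real or imaginary part of an eigenfunction, $\cJ G$ is a finite linear combination of generators of $\cD$.

Work for a moment in the Gaussian coordinates $(\eta,N)$, with weight one on $N$. Both $G$ and $\Delta\chi$ have finite $w$-weighted Dirichlet form, by \eqref{eq:an} and the boundedness of $\Delta$. In the complex Hermite basis, $\cJ_r$ and $\cJ$ are diagonal, and their eigenvalues are dominated by those of this form. Dominated convergence gives
\[
\E[\Delta\chi\,\cJ_rG]\to\E[\Delta\chi\,\cJ G]=0 .
\]
The terms of $\cJ_rG$ that involve $\partial_{Y_l}$ are $\cD$-measurable and contribute nothing. As $\chi$ is arbitrary, we obtain
\begin{equation}\label{eq:ward}
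\sum_i(Jc)_i\,\partial_i\partial^\alpha F=0\quad\text{a.s., for every }\alpha .
\end{equation}
The series converges absolutely by \eqref{eq:an} and \eqref{eq:c}.

\subsection{Conclusion}
Fix a typical point $\zeta$, and let $\zeta'$ differ from it in the first $r$ blocks only. By \eqref{eq:an}, the function $\zeta'\mapsto\sum_i(Jc(\zeta))_i\partial_iF(\zeta')$ is entire. By \eqref{eq:ward}, its Taylor series at $\zeta$ vanishes, so it is identically zero.

Let $\theta$ be a bounded real function of finitely many blocks. For large $r$, multiply by $\theta(\zeta')$ and integrate over the first $r$ blocks. This gives $\sum_i(Jc)_i\E[\theta\,\partial_iF|\text{blocks}>r]=0$. As $r\to\infty$, backward martingale convergence in the weighted space $\ell^2(w)$ and Kolmogorov's zero--one law give
\[
\sum_i(Jc)_ih_i=0,\qquad h_i=\E[\theta\,\partial_iF].
\]
Since $\cJ\Delta=\jj\Delta$, we have $\E(Jc)_i=\E[\Delta\,\cJ\eta_i]=-\jj\,\E[\Delta\eta_i]$. Hence $\Delta$ is orthogonal to $\sum_ih_i\eta_i$.

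Let $\cT\subset\cH_0$ be the closed span of all these variables $\sum_ih_i\eta_i$ and of the coordinates of the $Z_l$. Equivalently, $\cT$ is the smallest closed subspace that a.s.\ contains the $\eta$-gradients of all $F$ and $Z_l$. It is therefore invariant under rotations and under the chosen shifts. Removing the truncation from $\psi$, we have shown that
\begin{equation}\label{eq:perp}
U_k-\E[U_k|\cD]\ \perp\ \cT,\qquad k\in\cE .
\end{equation}

Write $U_k=\mu_k+r_k$, where $\mu_k$ is the coordinatewise projection onto $\cT$. Both terms transform like $U_k$ under the symmetries. They are therefore circularly symmetric, and $r_k\perp U_l$ for $l\ne k$. Since $g_k=0$, a translation of the Gaussian space along a coordinate of $r_k$ changes no $Y_l$. Since $r_k\perp\cT$, it changes no $Z_l$, $F$ or $\partial^\alpha F$ either. Thus $(r_k)_{k\in\cE}$ is independent of $\cD$, and the $r_k$ are mutually independent.

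It follows that $\E[U_k|\cD]=\E[\mu_k|\cD]$, and \eqref{eq:perp} becomes $\E|\mu_k|^2=\E|\E[\mu_k|\cD]|^2$. So $\mu_k$ is $\cD$-measurable. Given $\cD$, the $U_k$ are thus independent Gaussian vectors with means $\mu_k$ and deterministic covariances. Recall that $\E[\psi|D]\to\E[\psi|\cD]$ for all test functions. The truncated coordinates give $m_k\to\mu_k$ and $V_k\to\Cov(r_k)$. The other test functions and tightness then give $\nu_n(s)\to0$. \hfill\IEEEQED

\section{Proof of Theorem~\ref{th:main}}\label{app:main}
\subsection{Descent to a Fixed Point}
Suppose that $\kappa I\preceq\Lambda\preceq KI$, with $\kappa\ge0$. Let $u$ be continuous on $\{\kappa I\preceq Q\preceq(K+1)I\}$. On this set, let $\cV(Q)\subset\{0\prec V\preceq\Sigma\}$ be nonempty, with compact graph. We call $(u,\cV)$ \emph{admissible} if the following holds for all $V\in\cV(Q)$ and $Q'\succeq Q$ (respectively, $Q'\preceq Q$):
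\begin{itemize}
\item Inequality \eqref{eq:tX} holds with $u$ in place of $I_S$.
\item Some $V'\in\cV(Q')$ satisfies $V'\preceq V$ (respectively, $V'\succeq V$).
\end{itemize}
By Lemma~\ref{lem:basic}, $(I_S,\{\sV\})$ is admissible. Put $\cP(Q,V)=u(Q)+\Psi(V)-\ell(Q,V)$. Let $\cR(u,\Psi)$ be its minimum subject to $V\in\cV(Q)$ and $Q=\Lambda(V)$.

\begin{lemma}\label{lem:desc}
(i) The minimum exists. If $V\in\cV(Q)$ and $\Lambda(V)$ is comparable with $Q$, then $\cR(u,\Psi)\le\cP(Q,V)$.

(ii) Consider admissible pairs $(u_m,\cV_m)$ and channels $(\Psi_m,\Lambda_m)$, with common $\kappa,K$ and bounded $\Sigma_m$. Suppose that, whenever $Q_m\to Q$ and $V_m\in\cV_m(Q_m)$, we have $u_m(Q_m)\to I_S(Q)$, $V_m\to V=\sV(Q)$, $\Psi_m(V_m)\to\Psi(V)$ and $\Lambda_m(V_m)\to\Lambda(V)$. Then $\cR(u_m,\Psi_m)\to\cR$.
\end{lemma}
\begin{IEEEproof}
(i) Suppose that $Q_1=\Lambda(V)\succeq Q$, and choose $V_1\in\cV(Q_1)$ with $V_1\preceq V$. By \eqref{eq:tY} and \eqref{eq:tX},
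\[
\cP(Q_1,V_1)\le\cP(Q_1,V)\le\cP(Q,V).
\]
Also $\Lambda(V_1)\succeq Q_1$, so we can iterate. The iterates are monotone and converge to a fixed point. The other order is symmetric. Starting from $Q=KI$ shows that the compact set of fixed points is nonempty.

(ii) Limits of fixed points are fixed points, so $\liminf\cR(u_m,\Psi_m)\ge\cR$. For the converse, add to the $m$th channel a linear observation at SNR $tI$, where $0<t\le1$. The new channel satisfies
\[
\Psi_m\le\Psi_m^t\le\Psi_m+t\tr\Sigma_m,\qquad \Lambda_m^t(V)=tI+\Lambda_m\big((V^{-1}+tI)^{-1}\big)\succeq tI+\Lambda_m(V).
\]
Part (i), started from a minimizer for $\Psi_m^t$, gives $\cR(u_m,\Psi_m)\le\cR(u_m,\Psi_m^t)$. Let $(Q,V)$ attain $\cR$, and pick $V_m\in\cV_m(Q)$. For large $m$ we have $\Lambda_m^t(V_m)\succeq Q$. Part (i) then gives $\cR(u_m,\Psi_m^t)\le\cR+t\tr\Sigma_m+o(1)$. Now let $t\to0$.
\end{IEEEproof}

For $d=1$, all points are comparable. Part (i), with $K$ enlarged if necessary, gives $\cR\le\sup_v\cP(q,v)$ for every $q$. By \eqref{eq:tY}, equality holds at a minimizing fixed point. This proves the scalar form of the formula.

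\subsection{Reduction to the Smooth Model}
Let $\omega^{(1)},\omega^{(2)},\gamma$ be independent $\CN(0,1)$ variables. Take $\phi=\arg\omega^{(1)}$, and generate $B$ from $|\omega^{(1)}|$, $S$ from $(B,|\omega^{(2)}|)$, and $\Theta$ from $|\gamma|$. Then $X=x_*(\omega^{(1)},\omega^{(2)})$ is covariant, and we may take $\omega^{(1)}$ as the side information. By (A3), the covariant map $f_*(u,\gamma)=e^{\jj\arg\gamma}f(e^{-\jj\arg\gamma}u,\Theta)$ defines the same channel as $f$.

Project the values of $f_*$ and $x_*$ onto large balls, and apply the Ornstein--Uhlenbeck semigroup for a short time. This gives covariant approximations $g$ and $x_0$ with bounded derivatives. The mean-square Lipschitz constant of $g$ in $u$ is at most $\E L^2$. With a further vector $\omega^{(3)}\sim\CN(0,I_d)$, define a smooth model by
\begin{align*}
X&=x(\omega)=x_0(\omega^{(1)},\omega^{(2)})+\epsilon\omega^{(3)},\\
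B&=\sqrt s\,\big(\omega^{(1)}/\epsilon,\ \epsilon\omega^{(2)},\ \epsilon\omega^{(3)},\ \epsilon x(\omega)\big)+\text{noise},\\
Y&=\sqrt s\,\big(g(U,\gamma),\ \epsilon U,\ \epsilon\gamma\big)+\text{noise}.
\end{align*}
We choose $g$, then $x_0$, then $\epsilon$, and finally $s$ close to $1$.

After normalization, the first component of $B$ is a $\CN(0,1)$ variable $\hat\omega$ with $\|\hat\omega-\omega^{(1)}\|_2=O(\epsilon)$. Couple the smooth model with the original one driven by $(\hat\omega,\omega^{(2)},\gamma)$. The observations carrying a factor $\epsilon$ contain $O(\epsilon^2)$ nats per subcarrier. By the central limit theorem and (A2), the mean-square distance per sample between the noiseless outputs can be made arbitrarily small for large $n$.

Each rate is the difference of two terms of the form in Lemma~\ref{lem:basic}(i), the second conditioned on all source variables. Hence the two rates are arbitrarily close for large $n$. The same coupling and Lemma~\ref{lem:basic} verify the hypotheses of Lemma~\ref{lem:desc}(ii), so the two values of $\cR$ are close as well. It therefore suffices to prove the following for the smooth model: in any sequence of values of $n$, for almost every $s\in[1,2]$, there is a subsequence on which $R_n\to\cR$. Note that now $\Lambda\succeq\epsilon^2I$.

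\subsection{Interpolation}
Let $\pi=(\alpha,\beta,Q)$, where $\alpha,\beta>0$, $\alpha+\beta<1$ and $Q\succ0$. These triples are ordered componentwise. Independently for each $k$, reveal $Y_k$ with probability $\alpha$, reveal $Q^{1/2}U_k+W_k$ with probability $\beta$, and otherwise erase the sample. The configuration $\tau$ of these choices is known. Let $I_n(\pi)$ be the resulting mutual information per subcarrier, given the side information. It extends to the boundary, where
\begin{equation}\label{eq:ends}
I_n(1,0,Q)=R_n,\qquad I_n(0,1,Q)=I_S(Q),
\end{equation}
the latter by unitarity.

By circular symmetry, all time indices are equivalent. Let $D$ be the data with index $0$ erased. Then
\begin{equation}\label{eq:grad}
\nabla I_n=\E_\tau\Big(I(U_0;Y_0|D),\ I(U_0;Q^{1/2}U_0+W|D),\ \beta\,\E\Cov(U_0|D,Q^{1/2}U_0+W)\Big).
\end{equation}
Write $(\gamma_k)$ as the transform \eqref{eq:dft} of i.i.d.\ Gaussian variables, and append these to $\omega$ and $x$. By unitarity, the observations of $\epsilon\gamma_k$ can then be moved into $b$; for indices at which $Y_k$ is not revealed, they are independent of the rest. Thus $D$ has the form \eqref{eq:smooth} if we temporarily replace $Q$ by $sQ$.

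We next show that $V_n(\tau,s)=\E\Cov(U_0|D)$ concentrates in $\tau$. Let $\delta_l(\tau,s)\ge0$ be the increase of $\tr V_n$ when index $l$ is erased. Proposition~\ref{prop} with $\cE=\{0,l\}$ says that $U_0$ and $U_l$ are asymptotically conditionally independent. With Lemma~\ref{lem:basic}(i) and bounded fourth moments, this gives $\sup_{\tau,l}\int_1^2\delta_l\,ds\to0$. For any interval $\mathcal I\subset[1,2]$, the Efron--Stein inequality yields
\[
\E_\tau\Big|\int_{\mathcal I}(V_n-\E_\tau V_n)\,ds\Big|^2\le\sum_l\E_\tau\Big(\int_{\mathcal I}\delta_l\,ds\Big)^2\le o(1)\int_1^2\sum_l\E_\tau\delta_l\,ds .
\]
Here $\sum_l\E_\tau\delta_l=-(\alpha\partial_\alpha+\beta\partial_\beta)\E_\tau\tr V_n$, whose integral over $(\alpha,\beta)$ is at most $2\tr\Sigma$. Since $V_n$ is monotone in $s$, it is uniformly close in $L^1(ds)$ to its averages over a fine partition. Hence $\E_\tau|V_n-\E_\tau V_n|\to0$ in $L^1(d\alpha\,d\beta\,ds)$.

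Put $\bar V_n(\pi)=\E_\tau V_n$ and $\Omega(\pi,V)=\alpha\Psi(V)+\beta\ell(Q,V)$. Apply Proposition~\ref{prop} with $\cE=\{0\}$ and Lemma~\ref{lem:basic}(i) to \eqref{eq:grad}. Then integrate over $Q$ and undo its rescaling. Along a subsequence, for almost every $s$,
\[
\nabla I_n(\pi)-\nabla_\pi\Omega(\pi,\bar V_n(\pi))\to0\quad\text{in }L^1_{\mathrm{loc}}(d\pi),
\]
where $\nabla_\pi$ acts on the first argument only. Fix such an $s$.

The functions $I_n$ are uniformly Lipschitz for bounded $Q$. The $\bar V_n$ are order-reversing, and so have locally bounded variation. Moreover, $cI\preceq\bar V_n\preceq\Sigma$ for some $c>0$. Indeed, $D$ depends on the zeroth Fourier coefficient of $(\omega_i^{(3)})$ only through linear observations of bounded SNR. Along a further subsequence, $I_n\to I$ locally uniformly and $\bar V_n\to\bar V$ almost everywhere, with
\begin{equation}\label{eq:pde}
\nabla I(\pi)=\nabla_\pi\Omega(\pi,\bar V(\pi))\quad\text{a.e.}
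\end{equation}

\subsection{Selection of the Fixed Point}
Equation \eqref{eq:pde} is of the Hamilton--Jacobi type studied in \cite{chen}, where convexity selects the solution. We use the matrix order instead.

Let $\cV(\pi)$ be the set of essential limit points of $\bar V$ at $\pi$. It is nonempty and has closed graph. We claim that, for $V\in\cV(\pi)$ and $\pi'\succeq\pi$,
\begin{equation}\label{eq:T}
I(\pi')-\Omega(\pi',V)\le I(\pi)-\Omega(\pi,V),
\end{equation}
and that some $V'\in\cV(\pi')$ satisfies $V'\preceq V$. Put $h=\pi'-\pi$. For almost every $y$ near $\pi$, both \eqref{eq:pde} and $\bar V(y+th)\preceq\bar V(y)$ hold for almost all $t\in[0,1]$. We may also assume that $\bar V(y+h)\in\cV(y+h)$ and $\bar V(y+h)\preceq\bar V(y)$. Every component of
\[
\nabla_\pi\Omega(\pi,V)=\big(\Psi(V),\ \ell(Q,V),\ \beta(V^{-1}+Q)^{-1}\big)
\]
increases with $V$. Hence $I(y+th)-\Omega(y+th,\bar V(y))$ is nonincreasing in $t$. Letting $y\to\pi$ with $\bar V(y)\to V$ proves the claim. For $\pi'\preceq\pi$, the same argument gives \eqref{eq:T}, with $V'\succeq V$.

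In particular, $(I(\alpha,\beta,\cdot)/\beta,\ \cV(\alpha,\beta,\cdot))$ is admissible with $\kappa=\epsilon^2$. Define
\[
G(\alpha,\beta)=\beta\,\cR\big(I(\alpha,\beta,\cdot)/\beta,\Psi\big)=\min\big\{I(\alpha,\beta,Q)+\beta[\Psi(V)-\ell(Q,V)]\big\},
\]
where the minimum is over $V\in\cV(\alpha,\beta,Q)$ with $Q=\Lambda(V)$. Let $(Q,V)$ attain it, and let $(\alpha',\beta')$ be comparable with $(\alpha,\beta)$. Choose $V'\in\cV(\alpha',\beta',Q)$ comparable with $V$. Then $\Lambda(V')$ is comparable with $Q$. Lemma~\ref{lem:desc}(i), \eqref{eq:tY} and \eqref{eq:T} give, in turn,
\begin{align*}
G(\alpha',\beta')&\le I(\alpha',\beta',Q)+\beta'[\Psi(V')-\ell(Q,V')]\\
&\le I(\alpha',\beta',Q)+\beta'[\Psi(V)-\ell(Q,V)]\\
&\le G(\alpha,\beta)+(\alpha'-\alpha+\beta'-\beta)\,\Psi(V).
\end{align*}
This holds for increments of either sign. Thus $G$ is Lipschitz, and $\partial_\alpha G=\partial_\beta G$ wherever it is differentiable. So $G$ depends only on $\alpha+\beta$, and
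\[
G(1-2t,t)=G(t,1-2t),\qquad 0<t<1/2 .
\]
Let $t\to0$. By \eqref{eq:ends}, the left side tends to $\lim R_n$. On the right side, $I(t,1-2t,\cdot)/(1-2t)\to I_S$ locally uniformly. Suppose that $V_t\in\cV(t,1-2t,Q_t)$ and $(Q_t,V_t)\to(Q,V)$, with $Q\succ0$. Then the inequality in \eqref{eq:tX} holds for this $V$ and all comparable $Q'\succ0$. It forces $\nabla I_S(Q)=(V^{-1}+Q)^{-1}$, that is, $V=\sV(Q)$. By Lemma~\ref{lem:desc}(ii), the right side tends to $\cR$. \hfill\IEEEQED

\section{Proofs of Theorem~\ref{th:mimo} and Corollary~\ref{cor}}\label{app:mimo}
\subsection{Proof of Theorem~\ref{th:mimo}}
(a) The inverse DFT turns \eqref{eq:sys} into \eqref{eq:can}. Not knowing $H$ costs at most $I(H;(Y_i)|(A_k))=O(\log n)$ nats in total. The coherent rates are $O(|H|^2)$ uniformly in $n$, so dominated convergence applies.

(b) The zero-forcing output is a sufficient statistic. On subcarrier $i$, it is the DFT of $(\sa(U_k))$ plus noise of covariance $C_i$. Write this noise as $e^{\jj\phi_i}S_i'+\lambda W_i$. After an inverse DFT and division by $\lambda$, we obtain the stated canonical model. Its rate counts the information about both $S$ and $S'$. By the chain rule, we subtract the information about $S'$ given $S$, which is $\E\log\det(C/\lambda^2)$ per subcarrier. For a general fading law, replace $H$ by the equivalent matrix $(H^HH)^{1/2}$. By Lemma~\ref{lem:basic}(i), clipping changes the rate by an amount that vanishes as $c\to\infty$, uniformly in $n$.

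(c) The time-domain data samples are i.i.d.\ Gaussian. So the $A_k$ are i.i.d.\ scrambled copies of the stated source, and \eqref{eq:sys} is the canonical model with time and frequency exchanged. Assumption (A1) holds because $\sigma>0$. Given the phases, the information about the data is $I(A;Y)-I(A;Y|\text{data})$. Theorem~\ref{th:main} applies to both terms. In the second, the data are side information, so $I_S(Q)=\ell(Q,\sigma^2I)$ and $\sV\equiv\sigma^2I$. Its normalized limit is therefore $\Psi(\sigma^2I)$. \hfill\IEEEQED

\subsection{Proof of Corollary~\ref{cor}}
(a) Let $(Q,V)$ attain \eqref{eq:main}. Letting $V'\to0$ in \eqref{eq:tY} gives $R\ge I_S(Q)$. Moreover $Q=\Lambda(V)\succeq\Lambda(I)\succeq Q_0$, where the last step is the linear estimation bound.

For the remaining parts, note that when $d=1$ the minimizer $q$ satisfies
\begin{equation}\label{eq:low}
R\ge I_S(q),\qquad R\ge\Psi(v)-\log(1+qv)\quad(0<v\le1).
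\end{equation}

(b) The streams are independent, so zero forcing followed by separate decoding reduces the claim to $N_t=1$. The law of $\sa(U)$ has a nonatomic part, so $\Psi(1)\to\infty$ as $\rho\to\infty$. Since $R\le\mathsf H(S)$, \eqref{eq:low} forces $q\to\infty$, and then $R\to\mathsf H(S)$. For the additive model, $Q_0\to\delta^{-2}I$.

(c) The upper bound is immediate. For the lower bound, let $w=e^{-|u|^2}$, let $\{\cdot\}$ denote the fractional part, and put
\[
\sa_m(u)=\frac{u}{|u|}\sqrt{-\log\{mw\}}\;e^{2\pi\jj m^2w},\qquad m\in\mathbb N .
\]
This map is covariant and has unit output power. By the Riemann--Lebesgue lemma, $\sa_m(U)$ converges in law to $\CN(0,1)$ whenever $U$ has a density. Lower semicontinuity of mutual information and Fatou's lemma give $\liminf_m\Psi_m(v)\ge\log(1+\rho)$ for every $v>0$. By Lemma~\ref{lem:basic}(i), this remains true if we replace $\sa_m$ by a Lipschitz covariant map of unit output power within $L^2$ distance $1/m$.

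Along a subsequence on which $q_m\to\infty$, the first bound in \eqref{eq:low} tends to $\mathsf H(S)$. Along a subsequence on which $q_m$ is bounded, the second bound gives $\log(1+\rho)$, by letting $m\to\infty$ and then $v\to0$. \hfill\IEEEQED

\end{document}
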